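\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}\newcommand{\HH}{\mathcal H}\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}\newcommand{\EE}{\mathcal E}\newcommand{\YY}{\mathcal Y}
\newcommand{\bu}{\mathbf u}\newcommand{\bv}{\mathbf v}\newcommand{\bw}{\mathbf w}
\newcommand{\br}{\mathbf r}\newcommand{\by}{\mathbf y}
\newcommand{\bPsi}{\mathbf\Psi}\newcommand{\bXi}{\mathbf\Xi}
\newcommand{\sH}{\mathsf H}\newcommand{\sT}{\mathsf T}
\newcommand{\les}{\lesssim}\newcommand{\dd}{\,\mathrm d}
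\newcommand{\wick}[1]{{:}\,#1\,{:}}\newcommand{\jap}[1]{\langle#1\rangle}
\DeclareMathOperator{\Ent}{Ent}\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\He}{He}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}

\title{Exponential convergence to equilibrium for singular stochastic hyperbolic equations with additive space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study damped hyperbolic equations on $\T^d$ with dispersion $(-\Delta)^{s/2}$, space-time white noise, and a defocusing polynomial nonlinearity of any degree. Our range of $s$ contains the nonsingular regime $s>d$ and the singular case $s=d$, hence the hyperbolic $P(\Phi)_2$ model. We show that solutions started far from equilibrium are global and converge exponentially fast to the Gibbs measure. The initial datum can be any element of the energy space, or any such perturbation of a typical sample of the free field. We also prove exponential decay of relative entropy, and uniqueness of the invariant measure on a natural state space with no moment assumption. The proof uses entropy estimates in place of pathwise energy estimates.
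\end{abstract}

\section{Introduction}
We study the equation
\begin{equation}\label{eq}
u_{tt}+u_t+Lu+\wick{P'(u)}=\sqrt2\,\xi,\qquad L=1+(-\Delta)^{\frac s2},
\end{equation}
on the torus $\T^d$ with normalised Lebesgue measure. Here $\xi$ is space-time white noise, and $P(x)=\sum_{j=1}^ma_jx^j$ has even degree $m\ge4$ and $a_m>0$. We write $\bu=(u,u_t)$ and $\HH^a=H^a\times H^{a-s/2}$. The linear equation preserves $\mu=\mu^1\otimes\mu^2$, where $\mu^1$ is Gaussian with covariance $L^{-1}$ and $\mu^2$ is white noise. The expected equilibrium of \eqref{eq} is the Gibbs measure
\[
\dd\rho=\mathcal Z^{-1}e^{-V(u)}\dd\mu,\qquad V(u)=\int\wick{P(u)}.
\]

The measure $\mu$ lives on $\HH^\alpha$ exactly when $\alpha<\frac{s-d}2$. For $s>d$ the colons can be ignored. For $s\le d$ the equation is singular, and the counterterms must match the size of the high frequencies of the solution. Suppose that the initial datum is $\sqrt{\theta_0}\,\phi$ plus a smoother function, where $\phi$ is a sample of $\mu$ and $0\le\theta_0\le1$. At time $t$ the high frequencies then have temperature
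\[
\theta(t)=1-(1-\theta_0)e^{-t}.
\]
Accordingly, $\wick{u^j}$ stands for the limit of $\He_j(\Pi_Nu;\theta(t)\sigma_N)$. Here $\He_j(\cdot;\sigma)$ is the Hermite polynomial with variance $\sigma$, $\Pi_N$ projects onto the frequencies in $[-N,N]^d$, and
\[
\sigma_N=\int(\Pi_Nu)(0)^2\dd\mu\quad\text{if }s\le d,\qquad\sigma_N=0\quad\text{if }s>d.
\]
The choice $\theta_0=1$ gives the autonomous equation, and it is the one used to define $V$. The choice $\theta_0=0$ is the one suited to smooth data, which need a time-dependent renormalisation as in \cite{GKO}. For $s>d$ the equation does not depend on $\theta_0$.

For $s>d$ and $P=x^4/4$, Tolomeo \cite{T20} proved that $\rho$ is the only invariant measure on a Banach space $X^\alpha$, and that the time averages of the law converge to $\rho$ from every point of $X^\alpha$. No rate is obtained there, and the case $s=d$ is left open. For $s=d=2$, Gubinelli, Koch, Oh and Tolomeo \cite{GKOT} constructed global solutions for $\rho$-almost every datum. For other data their argument needs a cubic nonlinearity, and it gives bounds that grow double exponentially in time. Tolomeo \cite{T23} then proved ergodicity of $\rho$, and uniqueness among invariant measures under which the nonlinearity has a finite first moment.

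Rates of convergence are known in more regular settings, for instance for spatially regular noise \cite{Mar} and for the one-dimensional sine-Gordon equation \cite{Seong}. For the cubic equation on $\T^2$ with noise slightly smoother than white, Forlano and Tolomeo \cite{FT} obtained convergence without a rate. The closest quantitative result is due to Barashkov, Di Ges\`u and Laarne \cite{BDL}. They prove exponential decay in $L^2(\rho)$, with an explicit rate, for the hyperbolic $\Phi^4_2$ and sine-Gordon models. This covers initial laws with an $L^2$ density with respect to $\rho$. It does not cover a deterministic initial datum.

Our goal is to obtain an exponential rate from individual initial data, for every degree and in the singular case too. Let $\Ent$ denote relative entropy. For a Banach space $\YY$, let $\mathrm d_\YY(\nu,\nu')$ be the supremum of $\int F\dd(\nu-\nu')$ over $1$-Lipschitz functions $F:\YY\to[-1,1]$.

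\begin{Theorem}\label{main}
There exists $\varepsilon=\varepsilon(m)>0$ such that, for all $d\ge1$, $s>d-\varepsilon$, $\alpha<\frac{s-d}2$ and $\theta_0\in[0,1]$, the following holds with some constants $C,c>0$.
\begin{enumerate}[\upshape(i)]
\item There is a function $R\in L^1(\mu)$ with values in $[1,\infty]$ and the following property. For every $\phi$ with $R(\phi)<\infty$ and every $\bv_0\in\HH^{s/2-\varepsilon}$, the solution of \eqref{eq} with datum $\sqrt{\theta_0}\,\phi+\bv_0$ is almost surely global, and
\[
\mathrm d_{\HH^\alpha}\big(\Law\bu(t),\rho\big)\le C\big(R(\phi)+\|\bv_0\|_{\HH^{s/2-\varepsilon}}\big)e^{-ct}.
\]
\item Let $\theta_0=1$. Then $\rho$ is invariant for the semigroup $\PP_t$ of \eqref{eq}, which has a spectral gap in $L^2(\rho)$. Every probability measure $\nu$ of finite entropy satisfies
\[
\Ent(\nu\PP_t|\rho)\le Ce^{-ct}\big(1+\Ent(\nu|\rho)\big).
\]
\item Let $\theta_0=1$. Then $\rho$ is the only invariant probability measure concentrated on the set $X$ defined in \eqref{X}.
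\item Let $P=x^4/4$, $s>d$ and $\alpha>0$. For every $\bu_0$ in the space $X^\alpha$ of \cite{T20},
\[
\mathrm d_{X^\alpha}\big(\Law\bu(t),\rho\big)\le C(1+\|\bu_0\|_{X^\alpha})^4e^{-ct}.
\]
\end{enumerate}
\end{Theorem}

Part (iv) replaces the convergence of time averages in \cite[Theorem 1.1]{T20} by exponential convergence of the law, on the same space. Part (i) with $\theta_0=0$ applies to every deterministic datum of finite energy. For $s=d=2$ and $m\ge6$, even the global existence of these solutions appears to be new. Part (iii) contains the uniqueness result of \cite{T23}; see Remark \ref{compare}.

The theorem has the following limitations. Outside the setting of (iv), we do not prove almost sure global existence from every point of $X$. For a point of $X$ not covered by (i), we only show that the solution is global and equilibrates with positive probability. The rate $c$ is not explicit, and $\varepsilon$ is far from optimal.

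\subsection{Structure of the argument and organisation of the paper}
\begin{itemize}
\item Section 2 constructs the Wick powers and shows that the free energy controls the entropy. The estimates are of the kind used in \cite{BG}.
\item Section 3 gives global solutions with polynomial growth in time. The key observation is that $u/\sqrt\theta$ solves a Langevin equation at temperature one, with a time-dependent potential. Jarzynski's identity \cite{Jar} then bounds solutions of finite entropy. Our data have infinite entropy, so we shadow them by such solutions. For this we use a feedback control on the low modes, in the spirit of \cite{FT,T23}.
\item Section 4 proves (ii). We differentiate twice the Wasserstein distance from the law of the position to a fixed measure. This device is due to Lu \cite{Lu}, who treated convex potentials; see \cite{LL1,LL2} for semiconvex potentials and for the lattice sine-Gordon model. Wick polynomials are not uniformly semiconvex. We therefore transport to the Gaussian measure and use coercivity, at the price of an additive constant. A soft argument, related to \cite{Mic,Wang}, then yields exponential decay.
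\item Section 5 shows that polynomial growth implies exponential convergence, and concludes the proof.
\end{itemize}

\subsection{Mild formulation}
Throughout the paper we fix
\begin{equation}\label{param}
0<\kappa\le\frac1{8m},\qquad\delta=\frac\kappa{20m^3},\qquad\varepsilon=\frac\delta{4m},\qquad s>d-\varepsilon.
\end{equation}
We take $\kappa=\frac1{8m}$, except in the proof of (iv). Put $\omega_n=(1+|n|^s)^{1/2}$ and
\[
|\bv|_a^2=\sum_n\jap n^{-2a}\big(\omega_n^2|\hat v(n)|^2+|\hat v_t(n)|^2\big),
\]
which defines the norm of $\HH^{s/2-a}$. In the \emph{energy coordinates} $(\omega_n\hat u(n),\hat u_t(n))$, the linear propagator is
\begin{equation}\label{S}
S(t)=e^{-\frac t2}\left[\cos(t\lambda_n)I+\frac{\sin(t\lambda_n)}{\lambda_n}\begin{pmatrix}\frac12&\omega_n\\-\omega_n&-\frac12\end{pmatrix}\right],\qquad\lambda_n=\sqrt{\omega_n^2-\tfrac14}.
\end{equation}
In particular $|S(t)\bv|_a\les e^{-t/2}|\bv|_a$. For $\bu_*\in\HH^{-\delta}$, let
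\[
\bPsi(t)=S(t)\bu_*+\int_0^tS(t-t')\big(0,\sqrt2\,\xi(t')\big)\dd t',\qquad Z^N_j(t)=\He_j\big(\Pi_N\Psi(t);\theta(t)\sigma_N\big),
\]
where $\Psi$ is the first component of $\bPsi$ and $N$ is dyadic. For a family $Z=(Z_j)_{1\le j\le m}$ we set $Z_0=1$ and $\|Z\|=\max_{j\ge1}\|Z_j\|_{B^{-\delta/2}_{\infty,\infty}}$. We call $\bu_*$ \emph{admissible} if, almost surely, $Z^N$ has a limit $Z$ in $L^2_{\rm loc}(\R_+)$ for this norm.

Let $\bu_0=\bu_*+\bv_0$, with $\bu_*$ admissible and $\bv_0\in\HH^{s/2-\kappa}$. The solution of \eqref{eq} is defined as $\bu=\bPsi+\bv$, where
\begin{equation}\label{veq}
\bv(t)=S(t)\bv_0-\int_0^tS(t-t')\big(0,\NN(v,Z)\big)\dd t',\qquad\NN(v,Z)=\sum_{j=0}^{m-1}\frac{P^{(j+1)}(v)}{j!}Z_j.
\end{equation}

Fix $\bar\phi\sim\mu$, independent of everything else. Let $\bar\bPsi$ be the stationary linear solution with datum $\bar\phi$ and noise $\xi$, and let $\bar Z$ be its Wick powers, taken with $\theta\equiv1$. For admissible $\bu_*$ put
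\[
[\bu_*]^2=\E\int_0^\infty e^{t/5}\|Z(t)-\bar Z(t)\|^2\dd t.
\]
For $\theta_0=1$ we define
\begin{equation}\label{X}
X=\{\bu_*+\bv_0:\ [\bu_*]<\infty,\ \bv_0\in\HH^{s/2-\kappa}\}.
\end{equation}
Like $X^\alpha$, this set is defined by the decay of the linear evolution alone.

\subsection{Truncated system}
On $E_N\times E_N$, where $E_N=\Pi_NL^2$, we consider
\begin{equation}\label{eqN}
(\partial_t^2+\partial_t+L)u_N+\Pi_N\sum_{j=1}^mja_j\He_{j-1}(u_N;\theta(t)\sigma_N)=\sqrt2\,\Pi_N\xi.
\end{equation}
For fixed $N$, the usual energy estimate gives global solutions, with all moments if the datum has all moments. The remainder $\bv_N=\bu_N-\Pi_N\bPsi$ solves \eqref{veq} with datum $\Pi_N\bv_0$ and nonlinearity $\Pi_N\NN(v_N,Z^N)$. We write $\mu_N=\mu_N^1\otimes\mu^2_N$ for the projection of $\mu$.

\subsection{Notation and facts about entropy}
Constants may depend on $d,s,P,\theta_0,\kappa,\alpha$, but not on $N$ unless we say so. The filtration $\mathcal F_t$ is generated by the noise and the initial data. We use the following standard facts.
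\begin{enumerate}[(E1)]
\item $\Ent(\nu|\nu')$ is the supremum of $\int\varphi\dd\nu-\log\int e^\varphi\dd\nu'$ over bounded continuous $\varphi$, and it dominates this quantity for all $\varphi\in L^1(\nu)$. It is jointly weakly lower semicontinuous and decreases under Markov kernels. Moreover,
\[
\nu(B)\le\frac{\Ent(\nu|\nu')+\log2}{\log(1/\nu'(B))},\qquad\|\nu-\nu'\|_{TV}^2\le\tfrac12\Ent(\nu|\nu').
\]
A probability measure $\nu_1\le2\nu$ satisfies $\Ent(\nu_1|\nu')\le2\Ent(\nu|\nu')+2$.
\item (Talagrand \cite{Tal}.) Every law $n$ on $E_N$ is the law of a sum $Y+\Theta$ with $Y\sim\mu_N^1$ and $\E\|L^{1/2}\Theta\|_{L^2}^2\le2\Ent(n|\mu^1_N)$.
\item (Girsanov; see \cite{Leh}.) If $h$ is adapted and $G$ is measurable at the initial time, then $\Ent\big(\Law(G,\xi+h)\,|\,\Law(G,\xi)\big)\le\frac12\E\|h\|^2_{L^2_{t,x}}$.
\end{enumerate}

\section{Stochastic objects}
\subsection{Stochastic convolution}
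\begin{Lemma}\label{gauss}
Let $\bu_*=\sqrt{\theta_0}\,\phi$, where $\phi\sim\mu$ is independent of $(\xi,\bar\phi)$. In energy coordinates, the $n$-th mode of $\bPsi(t)$ has covariance $\theta(t)I+O(e^{-t}\omega_n^{-1})$, which is positive definite for $t>0$. The datum $\bu_*$ is almost surely admissible, and for every $q<\infty$
\[
\sup_{N,t}\E\|Z^N(t)\|^q<\infty,\qquad\E\|Z(t)-\bar Z(t)\|^2\les e^{-t}.
\]
In particular, $\int[\sqrt{\theta_0}\,\phi]^2\dd\mu(\phi)<\infty$.
\end{Lemma}
\begin{proof}
Since $\mu$ is invariant, the covariance is $I-(1-\theta_0)S(t)S(t)^*$. By \eqref{S}, $e^{t/2}S(t)$ is a rotation up to $O(\omega_n^{-1})$, which gives the expansion. The covariance is definite because the noise reaches both coordinates.

For a centred translation invariant Gaussian field $G$, let $|G|_*^2=\sup_n\jap n^{d-2\varepsilon}\E|\hat G(n)|^2$. Then
\[
|\Psi(t)|_*\les1,\qquad|\Psi(t)-\bar\Psi(t)|_*\les e^{-t/2},\qquad|(1-\Pi_N)\Psi(t)|_*\les N^{-\varepsilon/2}.
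\]
Consider the Wick product of $j\le m$ jointly translation invariant fields $G_i$. By Wick's theorem and the discrete convolution estimate, its $n$-th Fourier coefficient has variance $\les\jap n^{-d+2j\varepsilon}\prod|G_i|_*^2$. As $2j\varepsilon\le\delta/2$, hypercontractivity and Bernstein's inequality bound its norm in $L^q(\Omega;B^{-\delta/2}_{\infty,\infty})$ by $C_q\prod|G_i|_*$. By multilinearity, the claims hold if the Wick powers are taken with the exact variance of $\Pi_N\Psi(t)$. The convergence has a polynomial rate in $N$, so it is almost sure along dyadic $N$.

The exact variance equals $\theta(t)\sigma_N+c_N(t)$, where $c_N(t)$ is a sum over the retained modes. Its terms are $O(e^{-t}\omega_n^{-3})$ if $s\le d$, and $\omega_n^{-2}(1+O(e^{-t}))$ if $s>d$. In both cases $c_N(t)$ converges at a polynomial rate, and it is within $O(e^{-t})$ of its stationary value. We conclude because $\He_j(x;\sigma)$ is a linear combination of the terms $c^l\He_{j-2l}(x;\sigma+c)$.
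\end{proof}

\subsection{Invariant measure}
Let $\EE(\Theta)=\|L^{1/2}\Theta\|_{L^2}^2+\int\Theta^m$.
\begin{Lemma}\label{nonlin}
Write $\|v\|$ for the norm of $H^{s/2-\kappa}$. Then
\begin{align}
\|\NN(v,Z)\|_{H^{-\delta}}&\les(1+\|v\|)^m(1+\|Z\|),\label{N1}\\
\|\NN(v,Z)-\NN(v',Z')\|_{H^{-\delta}}&\les(1+\|v\|+\|v'\|)^m\big((1+\|Z'\|)\|v-v'\|+\|Z-Z'\|\big).\label{N2}
\end{align}
Let $Y\sim\mu^1_N$, and let $\Theta$ be any $E_N$-valued random variable. For $1\le j\le m$ and $0<\eta\le1$, each of the quantities
\[
I=\int\He_j(Y+\Theta;\sigma_N),\qquad I=\int\Theta\He_{j-1}(Y+\Theta;\sigma_N)
\]
satisfies
\begin{equation}\label{coer}
\E\Big|I-\mathbf 1_{j=m}\int\Theta^m\Big|\le\eta\,\E\,\EE(\Theta)+C\eta^{-2m}.
\end{equation}
\end{Lemma}
\begin{proof}
By \eqref{param}, $H^{s/2-\kappa}\subset B^\delta_{2m,\infty}$. Describing these Besov spaces by first differences and using H\"older's inequality, we see that a product of at most $m$ such functions lies in $B^\delta_{2,\infty}$. Multiplication maps $B^\delta_{2,\infty}\times B^{-\delta/2}_{\infty,\infty}$ into $B^{-\delta/2}_{2,\infty}\subset H^{-\delta}$. This gives \eqref{N1} and \eqref{N2}.

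Let $D_h\Theta=\Theta(\cdot+h)-\Theta$. For $1\le l\le m-1$,
\[
\|D_h(\Theta^l)\|_{L^1}\les\|\Theta\|_{L^m}^{l-1}\|D_h\Theta\|_{L^{m/2}}\les\|\Theta\|_{L^m}^{l-\frac1m}\|D_h\Theta\|_{L^2}^{\frac1m}\les|h|^{\frac1{4m}}(1+\EE(\Theta))^{1-\frac1{2m}}.
\]
Hence $\|\Theta^l\|_{B^\delta_{1,\infty}}\les(1+\EE(\Theta))^{1-1/(2m)}$ for $0\le l\le m-1$. By the binomial formula, $I-\mathbf 1_{j=m}\int\Theta^m$ is a linear combination of terms $\int\Theta^l\He_i(Y;\sigma_N)$ with $l\le m-1$ and $i\le m$. Duality, Young's inequality and Lemma \ref{gauss} give \eqref{coer}.
\end{proof}

For $0<\vartheta\le1$ we introduce the potentials
\[
V_N^\vartheta(w)=\sum_{j=1}^mb_j(\vartheta)\int\He_j(\Pi_Nw;\sigma_N),\qquad b_j(\vartheta)=a_j\vartheta^{\frac j2-1}-\mathbf 1_{j=2}\frac{(1-\vartheta)^2}{8\vartheta^2},
\]
and we put $V_N=V^1_N$. Lemma \ref{gauss} and hypercontractivity give, for $q\ge2$,
\begin{equation}\label{Vq}
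\|V_N^\vartheta\|_{L^q(\mu)}\les\vartheta^{-2}q^{m/2}.
\end{equation}

\begin{Lemma}\label{free}
Let $\nu$ be a law on $E_N\times E_N$ with finite moments and finite entropy. Define its free energy by $F^\vartheta(\nu)=\Ent(\nu|\mu_N)+\int V_N^\vartheta\dd\nu$. Then
\begin{gather}
\Ent(\nu|\mu_N)+\vartheta\Big|\int\partial_\vartheta V^\vartheta_N\dd\nu\Big|\le CF^\vartheta(\nu)+C\vartheta^{-C},\label{F1}\\
\int\|\He_j(w;\sigma_N)\|_{H^{-\delta}}^{1/m}\dd\nu\les1+\Ent(\nu|\mu_N)\qquad(j<m).\label{F2}
\end{gather}
\end{Lemma}
\begin{proof}
Write the position as $Y+\Theta$, as in (E2). Put $\sH=\Ent(\nu|\mu_N)$ and $U=b_m\E\int\Theta^m$. We have $|b_j|+\vartheta|b_j'|\les\vartheta^{-2}$. Apply \eqref{coer} with $\eta$ a small multiple of $\vartheta^{m/2+1}$. It shows that both
\[
\Big|\int V_N^\vartheta\dd\nu-U\Big|\qquad\text{and}\qquad\Big|\vartheta\int\partial_\vartheta V_N^\vartheta\dd\nu-\big(\tfrac m2-1\big)U\Big|
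\]
are at most $\frac12(\sH+U)+C\vartheta^{-C}$. Thus $F^\vartheta\ge\frac12(\sH+U)-C\vartheta^{-C}$, and \eqref{F1} follows. The proof of \eqref{N1} bounds the integrand in \eqref{F2} by $C(1+\|\Theta\|_{H^{s/2}})$ times a variable with bounded moments. This gives \eqref{F2}.
\end{proof}

Apply \eqref{F1} with $2P$ in place of $P$, with $\vartheta=1$, and with $\nu$ proportional to $e^{-2V_N}\mu_N$. We recover Nelson's bound $\sup_N\int e^{-2V_N}\dd\mu<\infty$. Since $V_N\to V$ almost surely, $e^{-V_N}\to e^{-V}$ in $L^1(\mu)$. So $\rho$ is well defined and equivalent to $\mu$. It is the weak limit of $\rho_N=\mathcal Z_N^{-1}e^{-V_N}\mu_N$, and $|\log\mathcal Z_N|\les1$.

\section{Local and global well posedness}
\subsection{Local well posedness}
\begin{Proposition}\label{lwp}
Let $\bu_*$ be admissible and $T\ge0$. Almost surely, for every $\bv(T)\in\HH^{s/2-\kappa}$, equation \eqref{veq} started at time $T$ has a unique maximal solution $\bv\in C([T,T^*);\HH^{s/2-\kappa})$. If $T^*<\infty$, then $|\bv(t)|_\kappa\to\infty$ as $t\to T^*$. On compact subintervals, $\bv$ depends continuously on $\bv(T)$, and $\bv_N\to\bv$ uniformly.

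If $T=0$, $\lambda\ge1$, $|\bv_0|_\delta\le\lambda$ and $\|Z\|_{L^2([0,1])}\le\lambda$, then $T^*>\tau:=c\lambda^{-2m-2}$ and $|\bv|_\delta\les\lambda$ on $[0,\tau]$.
\end{Proposition}
\begin{proof}
Use either norm $|\cdot|_\kappa$ or $|\cdot|_\delta$. By \eqref{N1} and \eqref{N2}, the right-hand side of \eqref{veq} is a contraction on a ball of radius $C\lambda$ on any interval $I$ for which $\lambda^m\int_I(1+\|Z\|)$ is small. This gives existence, uniqueness and the blowup criterion. The other claims follow from \eqref{N2}, Gronwall's inequality and the bound $\|1-\Pi_N\|_{H^{-\delta}\to H^{-\kappa}}\le N^{-\kappa/2}$.
\end{proof}

Thus $\bu$ is the limit of $\bu_N$. The time $T^*$ is the supremum of the times up to which $\bu_N-\Pi_N(\bPsi+S(\cdot)\bv_0)$ stays bounded in $\HH^{s/2-\kappa}$, uniformly in $N$. So $\bu$ and $T^*$ are measurable functions of $(\bu_0,\xi)$, independent of the decomposition of $\bu_0$. If $\theta_0=1$, then $\bPsi(t)$ is almost surely admissible by Fubini's theorem. Restarting \eqref{veq} at time $t$ then gives the Markov property.

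\subsection{Global well posedness}
Let $w=u/\sqrt\theta$. Then $\bw=(w,w_t)=\sT_t\bu$, where
\[
\sT_t(u,u_t)=\theta^{-1/2}\Big(u,\ u_t-\frac{\theta'}{2\theta}u\Big).
\]
Since $\theta'=1-\theta$, a direct computation gives
\begin{equation}\label{conj}
\theta^{-1/2}(\partial_t^2+\partial_t+L)u=\mathcal Dw-\frac{(1-\theta)^2}{4\theta^2}w,\qquad\mathcal D:=\partial_t^2+\theta^{-1}\partial_t+L.
\end{equation}
Also $\He_j(u;\theta\sigma_N)=\theta^{j/2}\He_j(w;\sigma_N)$. Therefore \eqref{eqN} becomes
\begin{equation}\label{weq}
\mathcal Dw_N+\nabla V_N^{\theta(t)}(w_N)=\sqrt{2/\theta}\ \Pi_N\xi.
\end{equation}
This is a Langevin equation at temperature one, with friction $1/\theta$.

\begin{Proposition}\label{entbound}
Let $\vartheta=\theta(T)>0$. Let $\bu=\bPsi+\bv$ be a solution started at time $T$ from an $\mathcal F_T$-measurable state such that $\Ent(\Law\sT_T\bu(T)|\mu)\le\Lambda$, where $\Lambda\ge1$. For every $\lambda\ge1$, with probability at least $1-\lambda^{-1}$, the solution is global and
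\[
|\bv(t)|_\kappa\le C|\bv(T)|_\kappa+C\vartheta^{-C}\big(\lambda\Lambda(1+t-T)\big)^{m^2}\qquad\text{for all }t\ge T.
\]
\end{Proposition}
\begin{proof}
Let $\Prob_N$ be the law of the solution of \eqref{weq} started at time $T$ from $\mu_N$. Put
\[
W_t=V_N^\vartheta(w_N(T))+\int_T^t\theta'\,\partial_\vartheta V_N^{\theta}(w_N)\dd t'.
\]
For continuous $g\ge0$ we have Jarzynski's relation, in the form
\begin{equation}\label{jar}
\int g(\bw_N(t))e^{-W_t}\dd\Prob_N\le\int g\,e^{-V_N^{\theta(t)}}\dd\mu_N.
\end{equation}
To see this, freeze the potential on each interval of a partition of $[T,t]$. On each interval the corresponding measure $e^{-V_N^\theta}\mu_N$ is invariant, whatever the friction. So \eqref{jar} is an identity for this process, if the integral in $W_t$ is replaced by the sum of the jumps of the potential. Refining the partition and using Fatou's lemma gives \eqref{jar}.

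Let $B$ be an event with $\Prob_N(B)=e^{-\ell}$. Let $Q=\Prob_N(\cdot|B)$, and let $Q_t$ be its marginal at time $t$. Take $g=\exp(\varphi+V_N^{\theta(t)})$ in \eqref{jar}, with $\varphi$ bounded and continuous. Since $\Ent(Q|\Prob_N)=\ell$, (E1) gives
\[
\int(\varphi+V_N^{\theta(t)})\dd Q_t-\int W_t\dd Q\le\ell+\log\int e^\varphi\dd\mu_N.
\]
Optimising in $\varphi$, we obtain $F^{\theta(t)}(Q_t)\le\ell+\int W_t\dd Q$. By H\"older's inequality and \eqref{Vq} with $q=2+\ell$, the first term of $W_t$ contributes at most $C\vartheta^{-2}(1+\ell)^{m/2}$. Hence, by \eqref{F1},
\[
F^{\theta(t)}(Q_t)\le C\vartheta^{-2}(1+\ell)^{m/2}+C\int_T^t\frac{\theta'}\theta\big(F^{\theta}(Q_{t'})+C\vartheta^{-C}\big)\dd t'.
\]
Since $\int_T^\infty\theta'/\theta=\log(1/\vartheta)$, Gronwall's inequality and \eqref{F1} yield
\[
\Ent(Q_t|\mu_N)\le C\vartheta^{-C}(1+\ell)^{m/2}\qquad\text{for all }t\ge T.
\]

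Let $J(t)$ be the $H^{-\delta}$ norm of the nonlinearity of \eqref{eqN}, and choose $B=\{J(t)>K\}$. By \eqref{F2}, $K^{1/m}\le C\vartheta^{-C}(1+\ell)^{m/2}$. This tail bound implies
\[
\|J(t)\|_{L^q(\Prob_N)}\le C\vartheta^{-C}q^{m^2}\qquad(q\ge1).
\]
By Minkowski's inequality, the same holds for the integral of $J$ over $I_n:=[T+n,T+n+1]$. Chebyshev's inequality and a union bound then give, for every $\ell\ge1$,
\[
\Prob_N\Big(\exists n\ge0:\ \int_{I_n}J>C\vartheta^{-C}(\ell+n+1)^{m^2}\Big)\le e^{-\ell}.
\]

Now start \eqref{eqN} from $\Pi_N\bu(T)$. The law of the path $\bw_N$ has entropy at most $\Lambda$ with respect to $\Prob_N$. Take $\ell=2\lambda\Lambda$. By (E1), the event above has probability at most $\lambda^{-1}$ for this path. Outside it, Duhamel's formula gives the claimed bound for $\bv_N$. So, with probability at least $1-\lambda^{-1}$, the bound holds for infinitely many $N$. Proposition \ref{lwp} transfers it to $\bv$ and shows that $T^*=\infty$.
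\end{proof}

The next lemma compares two solutions $\bu=\bPsi+\bv$ and $\tilde\bu=\tilde\bPsi+\tilde\bv$ driven by the same noise. Their Wick powers $Z$ and $\tilde Z$ may correspond to different values of $\theta_0$, and $\tilde\bv$ need only be defined from time $T$ on.

\begin{Lemma}\label{coupling}
Let $K\ge1$ and $0<\eta\le K$. Let $G$ be the event on which $\bv$ exists up to time $T$, $\tilde\bv$ is global, and
\begin{gather*}
|\bv(T)-\tilde\bv(T)|_\kappa^2+\int_T^\infty e^{(t-T)/5}\|Z-\tilde Z\|^2\dd t\le\eta^2,\\
\sup_{I_n}|\tilde\bv|_\kappa+\|\tilde Z\|_{L^2(I_n)}\le K_n:=K(n+1)^{m^2}\qquad\text{for all }n\ge0.
\end{gather*}
There is an adapted $h$, vanishing before $T$, such that $\|h\|_{L^2_{t,x}}\le C\eta K^{2m+2}$ surely and the following holds. On $G$, the solution $\bu^h$ with the datum of $\bu$ and the noise $\xi+h$ is global, and
\[
\bu^h=\bPsi+\tilde\bv+\br,\qquad|\br(t)|_\kappa\le C\eta e^{-(t-T)/10}\qquad(t\ge T).
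\]
\end{Lemma}
\begin{proof}
On $I_n$, let $M$ be the least dyadic number with $M^{\kappa/2}\ge C_1K_n^{m+1}$. Let $\br$ be the maximal solution of
\[
\br(t)=S(t-T)(\bv(T)-\tilde\bv(T))-\int_T^tS(t-t')\big(0,(1-\Pi_M)D\big)\dd t',
\]
where $D=\NN(\tilde v+r,Z)-\NN(\tilde v,\tilde Z)$. Put $h=\Pi_MD/\sqrt2$.

We work on $G$. Suppose that $|\br(t')|_\kappa\le C_0\eta e^{-(t'-T)/10}$ up to time $t$. By \eqref{N2},
\[
\|D\|_{L^2(I_n\cap[T,t];H^{-\delta})}\le C(C_0)K_n^{m+1}\eta e^{-n/10}.
\]
By the choice of $M$ and the decay of $S$, we get
\[
|\br(t)|_\kappa\le\big(C+C(C_0)C_1^{-1}\big)\eta e^{-(t-T)/10}.
\]
Choosing first $C_0$ and then $C_1$ large closes the bootstrap, so $\br$ is global. Since $\delta\le\kappa/2$, we also have $\|h\|_{L^2(I_n;L^2)}\les K_n^{2m+2}\eta e^{-n/10}$. Hence $\|h\|_{L^2_{t,x}}<C\eta K^{2m+2}$ on $G$. We switch $h$ off as soon as this bound is reached or one of the solutions ceases to exist. This keeps $h$ adapted and changes nothing on $G$.

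The function $\tilde\bv+\br$ solves \eqref{veq} with the additional forcing $\sqrt2h$. Replacing $\xi$ by $\xi+h$ adds to $\bPsi$ the term $\boldsymbol\Theta=\int S(t-t')(0,\sqrt2h)\dd t'$, which is a trigonometric polynomial in space. By the binomial formula, it replaces $\NN(v,Z)$ by $\NN(v+\Theta,Z)$. Uniqueness gives $\bu^h=\bPsi+\tilde\bv+\br$.
\end{proof}

We shall use the lemma with $K=\lambda^CN^{2\delta m^2}$. The value of $\delta$ in \eqref{param} was chosen so that
\begin{equation}\label{numerology}
N^{-\kappa/2}\big(N^{2\delta m^2}\big)^{2m+2}\le N^{-\kappa/4}.
\end{equation}

\begin{Proposition}\label{gwp}
There are $A<\infty$ and $R_0\in L^1(\mu)$ with the following property. If $R_0(\phi)<\infty$, then $\bu_*=\sqrt{\theta_0}\,\phi$ is admissible and $[\bu_*]\le R_0(\phi)$. Moreover, for all $\lambda\ge2$ and all $\bv_0$ with $|\bv_0|_\delta\le\lambda$,
\begin{equation}\label{growth}
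\Prob\big(T^*=\infty\text{ and }|\bv(t)|_\kappa\le(\lambda(1+t))^A\text{ for all }t\big)\ge1-R_0(\phi)\lambda^{-1/2}.
\end{equation}
\end{Proposition}
\begin{proof}
In Steps 1 and 2, $\phi\sim\mu$ is random, $\lambda$ is large, and $\bv_0$ is any measurable function of $\phi$ with $|\bv_0|_\delta\le\lambda$. We call an event \emph{likely} if its complement has probability $O(\lambda^{-1})$.

\emph{Step 1: a nearby state of finite entropy.}
By Lemma \ref{gauss} and Proposition \ref{lwp}, it is likely that $\bv$ exists on $[0,\tau]$, where $\tau=c\lambda^{-2m-2}$, with $|\bv|_\delta\les\lambda$. On $[\tau/2,\tau]$ we have $\theta\ge\tau/4$, so $\sT_t$ and $\sT_t^{-1}$ have norm at most $\lambda^C$.

By Lemma \ref{gauss}, the $n$-th mode of $\sT_{\tau/2}\bPsi(\tau/2)$ has a positive definite covariance $\Sigma_n=I+O(\lambda^C\omega_n^{-1})$ in energy coordinates. Applying $\Sigma_n^{-1/2}$ to each mode produces an $\mathcal F_{\tau/2}$-measurable variable $\bXi_0\sim\mu$. Since $|\Sigma_n^{1/2}-I|\le|\Sigma_n-I|$,
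\[
\E|\sT_{\tau/2}\bPsi(\tau/2)-\bXi_0|_\delta^2\le\lambda^C\sum_n\jap n^{-2\delta}\omega_n^{-2}\le\lambda^C.
\]
Let $\bXi$ solve $\mathcal D\Xi=\sqrt{2/\theta}\,\xi$ with $\bXi(\tau/2)=\bXi_0$. Then $\bXi(\tau)\sim\mu$. By \eqref{conj}, the difference $\by=\sT_t\bu-\bXi$ solves
\[
\mathcal Dy=g:=\tfrac14(1-\theta)^2\theta^{-5/2}u-\theta^{-1/2}\NN(v,Z).
\]
It is likely that $|\by(\tau/2)|_\delta<\lambda^C$ and $\|g\|_{L^2([\tau/2,\tau];H^{-\delta})}<\lambda^C$.

We now truncate $\by$ in an adapted way. We replace its datum by zero if the first bound fails or $T^*\le\tau/2$. We switch $g$ off when the second bound is reached or at $T^*$. Call the resulting solution $\by'$. The homogeneous flow of $\mathcal D$ does not increase $|\cdot|_\delta$. So $|\by'|_\delta\le\lambda^C$ surely, and it is likely that $\by'=\by$.

Let $\chi(t)$ vanish near $\tau/2$ and equal one near $\tau$, with $|\chi^{(k)}|\les\tau^{-k}$. The process $\Xi+\chi\Pi_Ny'$ solves the equation for $\Xi$, with the same datum and with the noise shifted by
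\[
\sqrt{\theta/2}\ \mathcal D(\chi\Pi_Ny').
\]
This shift is adapted, and its squared $L^2_{t,x}$ norm is at most $\Lambda:=\lambda^CN^{2\delta}$. Define
\[
\tilde\bu(\tau)=\sT_\tau^{-1}\big(\bXi(\tau)+\Pi_N\by'(\tau)\big),\qquad\tilde\bv(\tau)=\tilde\bu(\tau)-\bPsi(\tau).
\]
By (E3), $\Ent(\Law\sT_\tau\tilde\bu(\tau)|\mu)\le\Lambda$. Applying \eqref{conj} to $\Psi$ shows that $\sT_\tau\bPsi(\tau)-\bXi(\tau)\in\HH^{s/2-\delta}$ almost surely, so the same holds for $\tilde\bv(\tau)$. Finally, it is likely that
\[
|\bv(\tau)-\tilde\bv(\tau)|_\kappa=|\sT_\tau^{-1}(1-\Pi_N)\by(\tau)|_\kappa\le\eta:=\lambda^CN^{-\kappa/2}.
\]

\emph{Step 2: shadowing.}
Let $\tilde\bv$ solve \eqref{veq} from time $\tau$, with $\tilde Z=Z$. By Proposition \ref{entbound} and Lemma \ref{gauss}, the event $G$ of Lemma \ref{coupling} is likely, with $T=\tau$ and $K=\lambda^CN^{2\delta m^2}$. By \eqref{numerology}, we can choose $N$ comparable to a fixed power of $\lambda$ so that $\eta K^{2m+2}\le\lambda^{-1}$.

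On $G$, the remainder associated with the noise $\xi+h$ is $\tilde\bv+\br-\boldsymbol\Theta$, and $|\boldsymbol\Theta|_0\les\|h\|_{L^2_{t,x}}\les1$. So, for $A$ large, it is likely that this remainder satisfies the bound in \eqref{growth}. By (E1) and (E3), the laws of $(\phi,\xi+h)$ and $(\phi,\xi)$ are $O(\lambda^{-1})$ apart in total variation. Hence the event in \eqref{growth} is likely.

\emph{Step 3: uniformity in $\bv_0$.}
Let $p_\lambda(\phi)$ be the supremum, over $|\bv_0|_\delta\le\lambda$, of the conditional probability given $\phi$ that this event fails. Failure means that the bound is strictly violated at some time $t<T^*$. By Proposition \ref{lwp}, this is an open condition on $\bv_0$. By Fatou's lemma, the supremum can therefore be taken over a countable dense set. Thus $p_\lambda$ is measurable, and some measurable choice $\bv_0(\phi)$ attains at least half of it.

Step 2 now gives $\int p_\lambda\dd\mu\les\lambda^{-1}$. We take
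\[
R_0(\phi)=[\sqrt{\theta_0}\,\phi]+\sum_{\lambda\text{ dyadic}}\lambda^{1/2}p_\lambda(\phi),
\]
with $R_0=\infty$ on inadmissible data. Doubling $A$ takes care of non-dyadic $\lambda$.
\end{proof}

\section{Invariance and decay of entropy}
In this section $\theta_0=1$. By Proposition \ref{entbound} with $T=0$, the solution is almost surely global for $\mu$-almost every datum. The measure $\rho_N$ is invariant for the Langevin equation \eqref{eqN}.

\begin{Lemma}\label{hypo}
Let $\nu_t$ be the law of a solution of \eqref{eqN}, where $\nu_0$ has a bounded density with respect to $\rho_N$. Let $n_t$ be its position marginal, and put
\[
\sH(t)=\Ent(\nu_t|\rho_N),\qquad\sH_2(t)=\Ent(\nu_t|n_t\otimes\mu^2_N).
\]
Then, with $C$ independent of $N$ and $\nu_0$,
\begin{align}
\sH(T)+2\int_0^T\sH_2(t)\dd t&\le\sH(0)&&(T\ge0),\label{diss}\\
\sH(T)&\le CT^{-1}\sH(0)+C&&(T\ge1).\label{defect}
\end{align}
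\end{Lemma}
\begin{proof}
\emph{Step 1: dissipation.}
Alternate, for times of length $h$, the Hamiltonian flow and the Ornstein--Uhlenbeck process in the velocity. The first preserves $\sH$. The second preserves the position marginal. By the Gaussian logarithmic Sobolev inequality, it multiplies $\sH_2$ by at most $e^{-2h}$. So it lowers $\sH$ by at least $2h$ times the new value of $\sH_2$. The scheme converges in law as $h\to0$, because the coefficients are locally Lipschitz and there is no explosion. Lower semicontinuity and Fatou's lemma give \eqref{diss}.

\emph{Step 2: regularisation.}
Identify $E_N$ isometrically with $\R^D$. Write $(x_t,p_t)$ for the solution and $f_t=-Lx_t-\nabla V_N(x_t)-p_t$. Since $\nu_t$ is bounded by a fixed multiple of $\rho_N$, all moments are bounded in time.

Let $x_t^\epsilon=x_t+\epsilon\zeta$, where $\zeta$ is an independent standard Gaussian vector, and let $n=n^\epsilon_t(y)>0$ be its density. Let $\beta(t,y)$ and $\Sigma(t,y)$ be the conditional mean and covariance of $p_t$ given $x_t^\epsilon=y$. It\^o's formula gives
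\begin{equation}\label{euler}
\partial_tn+\dv(n\beta)=0,\qquad a:=\partial_t\beta+\beta\cdot\nabla\beta=\E[f_t|x^\epsilon_t=y]-\frac{\dv(n\Sigma)}n.
\end{equation}
For a polynomial $g$ of $(x_t,p_t)$, differentiating the Gaussian kernel gives
\[
\nabla\big(n\,\E[g|x_t^\epsilon=y]\big)=-\epsilon^{-1}n\,\E[g\zeta|x_t^\epsilon=y].
\]
So $\beta$ is $C^1$, and $\beta,\Sigma,a$ are polynomials in conditional moments of $(p_t,f_t,\zeta)$. In particular they are bounded in every $L^q(n)$, uniformly in $t$.

A solution of the continuity equation with a locally Lipschitz and integrable velocity field is transported by the flow of that field \cite[Proposition 8.1.8]{AGS}. Hence there is a process $X_t$ with law $n_t^\epsilon$ such that $\dot X=\beta(t,X)$ and $\ddot X=a(t,X)$. By the moment bounds, $t\mapsto X_t$ is $C^2$ with values in $L^2(\Omega)$.

\emph{Step 3: the second derivative of the Wasserstein distance.}
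We follow the computation in \cite{Lu}. Let $\mathsf w_\epsilon(t)=\frac12W_2^2(n_t^\epsilon,\mu^1_N)$. Fix $t$, and let $\Gamma$ be the optimal map from $n=n^\epsilon_t$ to $\mu_N^1$. It is the gradient of a convex function. Its pointwise derivative $D\Gamma$ satisfies $n=\mu_N^1(\Gamma)\det D\Gamma$ almost everywhere, where $\mu_N^1$ also denotes the density \cite[Theorems 2.12 and 4.8]{Vil}.

We have $\mathsf w_\epsilon(t')\le\frac12\E|X_{t'}-\Gamma(X_t)|^2$, with equality at $t'=t$. So the symmetric second difference quotients of $\mathsf w_\epsilon$ are uniformly bounded above. Their upper limit at $t$ is at most
\[
\mathcal Q=\int\big(|\beta|^2+\langle y-\Gamma(y),a\rangle\big)n\dd y.
\]
Insert \eqref{euler}, and integrate the term $\dv(n\Sigma)$ by parts against a cutoff $\chi(y/R)$. The error from the gradient of the cutoff tends to zero by the moment bounds. The distributional derivative of $\Gamma$ is a nonnegative matrix measure that dominates $D\Gamma$, and $\Sigma\ge0$. Writing $Y=\Gamma(x_t^\epsilon)$, we obtain
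\[
\mathcal Q\le\int\big(|\beta|^2+\tr\Sigma-\tr(\Sigma\,D\Gamma)\big)n\dd y+\E\langle x_t^\epsilon-Y,f_t\rangle.
\]

For positive matrices, $\tr(\Sigma\,D\Gamma)\ge D+\log\det\Sigma+\log\det D\Gamma$. Among laws with given mean and covariance, the Gaussian has the least entropy relative to $\mu_N^2$. Together with convexity of the entropy, this gives
\[
\int\big(|\beta|^2+\tr\Sigma-D-\log\det\Sigma\big)n\dd y\le2\sH_2(t).
\]
In particular $\int|\beta|^2n\le2\sH_2(t)$. The equation for $\det D\Gamma$ gives
\[
-\int n\log\det D\Gamma=-\Ent(n|\mu^1_N)+\tfrac12\E|L^{1/2}x_t^\epsilon|^2-\tfrac12\E|L^{1/2}Y|^2.
\]
Put $\Theta=x_t-Y$. The last two terms combine with the term $-Lx_t$ of $f_t$ to give $-\frac12\E|L^{1/2}\Theta|^2+O(\epsilon)$. Here $O(\epsilon)$ is uniform in $t$, but may depend on $N$ and $\nu_0$. The friction term satisfies
\[
|\E\langle x^\epsilon_t-Y,p_t\rangle|=\Big|\int\langle y-\Gamma,\beta\rangle n\Big|\le\tfrac18\E|L^{1/2}\Theta|^2+4\sH_2(t)+O(\epsilon).
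\]
Altogether,
\[
\mathcal Q\le6\sH_2(t)-\Ent(n|\mu^1_N)-\tfrac38\E|L^{1/2}\Theta|^2-\E\langle\Theta,\nabla V_N(x_t)\rangle+O(\epsilon).
\]
Now $x_t=Y+\Theta$ with $Y\sim\mu_N^1$. So \eqref{coer}, with $\eta$ small, yields
\[
\tfrac38\E|L^{1/2}\Theta|^2+\E\langle\Theta,\nabla V_N(x_t)\rangle\ge\E V_N(x_t)-C,
\]
since the leading terms leave $(m-1)a_m\E\int\Theta^m$ in our favour. By Fatou's lemma, in the sense of distributions,
\[
\mathsf w_\epsilon''\le6\sH_2-\Ent(n_t^\epsilon|\mu_N^1)-\E V_N(x_t)+C+O(\epsilon).
\]
Let $\epsilon\to0$, using lower semicontinuity. Since $\sH=\Ent(n_t|\mu_N^1)+\sH_2+\E V_N+\log\mathcal Z_N$, the function $\mathsf w=\frac12W_2^2(n_t,\mu^1_N)$ satisfies
\begin{equation}\label{second}
\mathsf w''\le7\sH_2-\sH+C.
\end{equation}

\emph{Step 4: conclusion.}
The function $\sH$ is nonincreasing. By (E2) and \eqref{F1}, $0\le\mathsf w(t)\le C(1+\sH(0))$. Test \eqref{second} against $\chi(t/T)$, where $\chi\in C_c^\infty(0,1)$, $0\le\chi\le1$ and $\int\chi=\frac12$. Using \eqref{diss}, we get
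\[
\tfrac T2\sH(T)\le\tfrac72\sH(0)+CT^{-1}(1+\sH(0))+CT,
\]
which implies \eqref{defect}.
\end{proof}

\begin{Proposition}\label{limit}
The measure $\rho$ is invariant. If $\Ent(\nu|\rho)<\infty$, then \eqref{diss} and \eqref{defect} hold for $\nu_t=\nu\PP_t$, with $\rho$ and $\mu^2$ in place of $\rho_N$ and $\mu^2_N$.
\end{Proposition}
\begin{proof}
Let $\nu=f\rho$ with $f$ bounded. The normalised measures proportional to $fe^{-V_N}\mu$ converge to $\nu$ in total variation. Their entropies relative to $\mathcal Z_N^{-1}e^{-V_N}\mu$ converge to $\Ent(\nu|\rho)$, and projection onto $E_N\times E_N$ does not increase entropy. Use these projections as initial laws for \eqref{eqN}. By Proposition \ref{lwp}, the laws at time $t$ converge weakly in $\HH^{-\delta}$ to $\nu\PP_t$. Lower semicontinuity and Fatou's lemma give both inequalities, and $f=1$ gives invariance. For general $f$, apply this to the normalisation of $\min(f,R)$ and let $R\to\infty$.
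\end{proof}

From now on we write $\sH(\nu)=\Ent(\nu|\rho)$, and we fix $T_0$ and $C_0\ge1$ such that
\begin{equation}\label{contract}
\sH(\nu\PP_{T_0})\le\tfrac14\sH(\nu)+C_0.
\end{equation}

\begin{Proposition}\label{gap}
If $f\in L^2(\rho)$ has mean zero, then $\|\PP_tf\|_{L^2(\rho)}\le Ce^{-ct}\|f\|_{L^2(\rho)}$.
\end{Proposition}
\begin{proof}
Let $\mathcal A=\PP_{T_0}\PP_{T_0}^*$, a symmetric Markov operator on $L^2(\rho)$. For a set $B$, put $q(B)=\langle\mathbf 1_B,(1-\mathcal A)\mathbf 1_B\rangle$. This is the probability that one stationary step of $\mathcal A$ starts in $B$ and leaves it. Hence $q(B\cap B')\le q(B)+q(B')$.

Cheeger's inequality \cite{LS} states that a symmetric Markov operator has a spectral gap if
\begin{equation}\label{cheeger}
\inf\big\{q(B)/\rho(B):\ 0<\rho(B)\le\tfrac12\big\}>0.
\end{equation}
Since $\langle f,\mathcal Af\rangle=\|\PP_{T_0}^*f\|^2$, it suffices to prove \eqref{cheeger}.

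\emph{Step 1: small sets expand.}
Let $f=\mathbf 1_B/\rho(B)$. By Jensen's inequality and \eqref{contract}, the measure $(\mathcal Af)\rho$ has entropy at most $\frac14\log(1/\rho(B))+C_0$. By (E1), there is $\beta_0>0$ such that this measure gives mass at most $\frac12$ to $B$ whenever $\rho(B)\le\beta_0$. For such sets, $q(B)\ge\rho(B)/2$.

\emph{Step 2: there are no invariant sets.}
Suppose that $q(B)=0$ and $\rho(B)>0$, and let $\nu=f\rho$ with $f$ as above. Then $\mathcal Af=f$, so $\sH(\nu\PP_{T_0})=\sH(\nu)$. By \eqref{diss} and weak continuity, $\nu_t=n_t\otimes\mu^2$ on $[0,T_0]$. In particular $f$ depends only on $u$.

Let $g(u)$ be a smooth cylindrical function with bounded derivatives. Then $\frac{\mathrm d}{\mathrm dt}\E g(u)=\E\langle\nabla g(u),u_t\rangle=0$, so $\nu_t=\nu$. By \eqref{N2}, $\NN(v,Z)$ is the limit $\wick{P'(u)}$ of $\wick{P'(\Pi_Nu)}$. Let $e$ be an element of the real Fourier basis, with $Le=\omega^2e$. It\^o's formula for $g(u)\langle u_t,e\rangle$ gives
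\[
\int\big(\partial_eg-g\,\langle Lu+\wick{P'(u)},e\rangle\big)f\dd\rho=0.
\]
Write $u=re+u'$ with $u'\perp e$. For almost every $u'$, the function $V(re+u')$ is a polynomial in $r$ with derivative $\langle\wick{P'(u)},e\rangle$, because it is a limit of such polynomials of degree at most $m$. Taking $g=g_1(r)g_2(u')$, we find that for almost every $u'$
\[
\int f\,\partial_r\big(g_1e^{-V-\omega^2r^2/2}\big)\dd r=0\qquad\text{for all }g_1\in C_c^\infty(\R).
\]
So $f$ does not depend on $r$. As $e$ is arbitrary, Kolmogorov's zero-one law for $\mu$ shows that $f$ is constant. Hence $\rho(B)=1$.

\emph{Step 3: proof of \eqref{cheeger}.}
Suppose that \eqref{cheeger} fails. By Step 1, there are sets $B_k$ with $\beta_0\le\rho(B_k)\le\frac12$ and $q(B_k)\to0$. Along a subsequence, $\mathbf 1_{B_k}$ converges weakly to some $g$, and $\langle g,(1-\mathcal A)g\rangle=0$ by lower semicontinuity. The level sets of $g$ then have $q=0$. By Step 2, $g$ is a constant $\gamma\in[\beta_0,\frac12]$.

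Fix $l$ with $\gamma^l<\beta_0$, and choose $1\ll k_1\ll\dots\ll k_l$. The set $B=B_{k_1}\cap\dots\cap B_{k_l}$ has measure arbitrarily close to $\gamma^l$, while $q(B)$ is arbitrarily small. This contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Only the entropy bound remains. Let $\mathcal K=\{\nu:\sH(\nu)\le2C_0\}$, a set preserved by $\PP_t$. By \eqref{contract},
\begin{equation}\label{enter}
\sH(\nu\PP_t)\le Ce^{-ct}\sH(\nu)+\tfrac43C_0.
\end{equation}
So $\nu$ enters $\mathcal K$ by a time $t_*\le C\log(2+\sH(\nu))$.

The densities in $\mathcal K$ are uniformly integrable. Truncating them and using Proposition \ref{gap}, we find $t_1$ such that $\|\nu\PP_{t_1}-\nu'\PP_{t_1}\|_{TV}\le\frac12$ for all $\nu,\nu'\in\mathcal K$. Removing a common part of mass $\frac12$, we can write
\[
\nu\PP_{t_1}-\nu'\PP_{t_1}=\tfrac12(\nu_1-\nu_1')
\]
with probability measures $\nu_1\le2\nu\PP_{t_1}$ and $\nu_1'\le2\nu'\PP_{t_1}$. By (E1) and \eqref{enter}, these return to $\mathcal K$ within a fixed time. By induction, there is $t_2$ such that, for $\nu\in\mathcal K$, the density of $\nu\PP_{kt_2}$ is $1+2^{-k}(f_k-f_k')$ with $f_k\rho,f_k'\rho\in\mathcal K$.

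The convex function $\Phi(x)=x\log x-x+1$ is increasing on $[1,\infty)$ and is at most $1-x$ on $[0,1]$. Therefore
\[
\sH(\nu\PP_{kt_2})\le2^{-k}\int\big(\Phi(1+f_k)+f_k'\big)\dd\rho\les2^{-k}.
\]
For general $\nu$ and $t\ge t_*$, this gives $\sH(\nu\PP_t)\les e^{-c(t-t_*)}$. After decreasing $c$, we have $e^{ct_*}\le2+\sH(\nu)$. The claim follows for $t\ge t_*$, and it follows from \eqref{enter} for $t\le t_*$.
\end{proof}

\section{Ergodicity}
\subsection{Exponential convergence}
We return to general $\theta_0$. Let $\YY$ be a separable Banach space such that
\[
\HH^{s/2-\kappa}\hookrightarrow\YY\hookrightarrow\HH^{-\delta},\qquad\mu(\YY)=1,\qquad\|S(t)\|_{\YY\to\YY}\les e^{-t/8}.
\]

\begin{Proposition}\label{criterion}
Let $\bu_0=\bu_*+\bv_0$ be deterministic, with $[\bu_*]+\|\bu_*\|_\YY+|\bv_0|_\kappa\le R$ and $R\ge2$. Suppose that for every $\lambda\ge R$ the event in \eqref{growth} has probability at least $1-R\lambda^{-1/2}$. Then
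\[
\mathrm d_\YY(\Law\bu(t),\rho)\le CRe^{-ct},
\]
where $C$ and $c$ may depend on $A$ and $\YY$, but not on $R$ or $\bu_0$.
\end{Proposition}
\begin{proof}
Let $t=2T$ and $\lambda=e^{aT}$, where $a>0$ is a small constant chosen at the end. We may assume that $\lambda$ is large and $\lambda\ge\max(R^2,T)$, since otherwise the claim is trivial. We now call an event likely if its complement has probability $O(R\lambda^{-1/2})$.

By the hypothesis, Lemma \ref{gauss} and \eqref{N1}, it is likely that $\|\NN(v,Z)\|_{L^2([0,T];H^{-\delta})}<\lambda^C$. Let $g$ be $-\NN(v,Z)$, switched off when this bound is reached. Put
\[
\tilde\bv(T)=\Pi_N\int_0^TS(T-t')(0,g)\dd t',\qquad\tilde\bu(T)=\bar\bPsi(T)+\tilde\bv(T).
\]
Then $\tilde\bu(T)$ is the value of the stationary linear solution when the noise is shifted by $\Pi_Ng/\sqrt2$. By (E3), its law $\nu$ satisfies $\Ent(\nu|\mu)\le\Lambda:=\lambda^CN^{2\delta}$.

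Let $\tilde\bu=\bar\bPsi+\tilde\bv$ solve the autonomous equation from time $T$, and apply Lemma \ref{coupling} with $\tilde Z=\bar Z$. By Duhamel's formula and the definition of $[\bu_*]$, the first condition defining $G$ is likely with
\[
\eta=\lambda^C\big(N^{-\kappa/2}+e^{-T/10}\big).
\]
By Proposition \ref{entbound} and Lemma \ref{gauss}, the second is likely with $K=\lambda^CN^{2\delta m^2}$. Using \eqref{numerology}, we choose $N$ comparable to a fixed power of $\lambda$, and then $a$ small, so that $\eta K^{2m+2}\le\lambda^{-1}$. The laws of $\bu^h(2T)$ and $\bu(2T)$ are then $O(\lambda^{-1})$ apart in total variation. On $G$ we have
\[
\bu^h(2T)-\tilde\bu(2T)=S(2T)(\bu_*-\bar\phi)+\br(2T),\qquad|\br(2T)|_\kappa\les\lambda^{-1}.
\]
Since $\E\|\bar\phi\|_\YY<\infty$ by Fernique's theorem, it follows that
\begin{equation}\label{half}
\mathrm d_\YY(\Law\bu(2T),\nu\PP_T)\les R\lambda^{-1/2}+Re^{-T/4}.
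\end{equation}

It remains to compare $\nu\PP_T$ with $\rho$. Let $\ell=2\lambda\Lambda$ and $B=\{V\le C\ell^{m/2}\}$. By \eqref{Vq}, $\mu(B^c)\le e^{-\ell}$, so $\nu(B^c)\le\lambda^{-1}$ by (E1). The conditioned measure $\nu'=\nu(\cdot|B)$ is at most $2\nu$, and therefore
\[
\Ent(\nu'|\rho)=\Ent(\nu'|\mu)+\int V\dd\nu'+\log\mathcal Z\le\lambda^C,
\]
with $C$ independent of $a$. Theorem \ref{main}(ii) and (E1) give $\|\nu\PP_T-\rho\|_{TV}\les\lambda^{-1}+\lambda^Ce^{-cT}$. We decrease $a$ once more and combine this with \eqref{half}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
We may assume $\alpha\ge-\delta$. Letting $\lambda\to\infty$ in Proposition \ref{gwp} shows that the solution is almost surely global. The same proposition verifies the hypothesis of Proposition \ref{criterion} for $\YY=\HH^\alpha$, with
\[
R=2+R_0(\phi)+\|\phi\|_{\HH^\alpha}+|\bv_0|_\delta.\qedhere
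\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iv)]
The space $X^\alpha$ is the closure of the trigonometric polynomials for the norm
\[
\sup_{t\ge0}e^{t/8}\|S(t)\bu\|_{\mathscr C^\alpha},\qquad\mathscr C^\alpha=W^{\alpha,\infty}\times W^{\alpha-s/2,\infty}.
\]
By \cite[Sections 1.4 and 2]{T20}, $\mu(X^\alpha)=1$ and the stochastic convolution has continuous paths in $\mathscr C^\alpha$. Choose $\kappa<\frac{s-d}2-\alpha$ in \eqref{param}. By Sobolev embedding, $\YY=X^\alpha$ satisfies our assumptions.

Take $\bu_*=\bu_0$ and $\bv_0=0$. This datum is admissible, with $Z_j=\Psi^j$. Since $\bPsi-\bar\bPsi=S(t)(\bu_0-\bar\phi)$, we have $[\bu_0]\les(1+\|\bu_0\|_{X^\alpha})^4$.

Polynomial growth follows from the energy estimate of \cite[Section 3.2]{T20}, which we recall. Let $E=1+\frac12|\bv|_0^2+\frac14\int v^4$. Then
\[
\frac{\mathrm d}{\mathrm dt}\Big(E+\int v^3\Psi\Big)=-\int v_t^2+\int v^3\partial_t\Psi-\int v_t(3v\Psi^2+\Psi^3).
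\]
Interpolating between $\|v^3\|_{B^{s/2}_{1,\infty}}\les\|v\|_{L^4}^2\|v\|_{H^{s/2}}\les E$ and $\|v^3\|_{L^1}\les E^{3/4}$, we bound the right-hand side by $CE^{1-\alpha/(2s)}(1+\|\bPsi\|_{\mathscr C^\alpha})^3$. Hence $E(t)$ is bounded by a polynomial in $t$ and $\sup_{[0,t]}\|\bPsi\|_{\mathscr C^\alpha}$.

By stationarity of $\bar\bPsi$, Fernique's theorem and a union bound, this supremum is at most $\|\bu_0\|_{X^\alpha}+\lambda(1+t)$ for all $t$, with probability $1-O(\lambda^{-2})$. So Proposition \ref{criterion} applies with $R=C(1+\|\bu_0\|_{X^\alpha})^4$.
\end{proof}

\subsection{Uniqueness of the invariant measure}
\begin{proof}[Proof of Theorem \ref{main}(iii)]
By Lemma \ref{gauss}, $\rho$ is concentrated on $X$. Let $F$ be bounded and Lipschitz on $\HH^{-\delta}$, and let $\tilde\bu$ be the solution with datum $\bar\phi$. By Proposition \ref{gap}, Birkhoff's theorem and the equivalence of $\mu$ and $\rho$,
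\begin{equation}\label{birk}
\frac1k\sum_{j<k}F(\tilde\bu(j))\to\int F\dd\rho\qquad\text{almost surely}.
\end{equation}

Fix $\bu_0\in X$, and apply Lemma \ref{coupling} with $T=0$ and $\eta=K$. By Proposition \ref{entbound} and the definition of $X$, the event $G$ has positive probability when $K$ is large. On $G$ we have $\|\bu^h(t)-\tilde\bu(t)\|_{\HH^{-\delta}}\to0$. By (E3), the law of $\xi+h$ is absolutely continuous with respect to that of $\xi$. Hence, with positive probability, the solution from $\bu_0$ is global and satisfies \eqref{birk}.

Now let $\nu$ be invariant and concentrated on $X$. By the ergodic theorem for stationary Markov chains, for $\nu$-almost every $\bu_0$ these averages converge almost surely to a deterministic number $F^*(\bu_0)$, and $\int F^*\dd\nu=\int F\dd\nu$. The previous paragraph forces $F^*(\bu_0)=\int F\dd\rho$. Since $F$ is arbitrary, $\nu=\rho$.
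\end{proof}

\begin{Remark}\label{compare}
Suppose that $\nu$ is invariant and $\int\|\wick{P'(u)}\|_{H^{-\kappa}}\dd\nu<\infty$. This is the moment condition of \cite{T23}, where the Sobolev exponent is taken small. For a two-sided stationary solution, Duhamel's formula gives
\[
\bu(0)=\int_{-\infty}^0S(-t)\big(0,\sqrt2\,\xi\big)\dd t-\int_{-\infty}^0S(-t)\big(0,\wick{P'(u)}\big)\dd t.
\]
The first term has law $\mu$, and the second converges almost surely in $\HH^{s/2-\kappa}$. So $\nu$ is concentrated on $X$, and Theorem \ref{main}(iii) applies.
\end{Remark}

\begin{thebibliography}{99}\small
\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem{BDL} N. Barashkov, G. Di Ges\`u, P. Laarne, \emph{$L^2$ convergence rates for singular stochastic wave dynamics}, arXiv:2610.17815.
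\bibitem{BG} N. Barashkov, M. Gubinelli, \emph{A variational method for $\Phi^4_3$}, Duke Math. J. 169 (2020).
\bibitem{FT} J. Forlano, L. Tolomeo, \emph{On the unique ergodicity for a class of 2 dimensional stochastic wave equations}, Trans. Amer. Math. Soc. 377 (2024).
\bibitem{GKO} M. Gubinelli, H. Koch, T. Oh, \emph{Renormalization of the two-dimensional stochastic nonlinear wave equations}, Trans. Amer. Math. Soc. 370 (2018).
\bibitem{GKOT} M. Gubinelli, H. Koch, T. Oh, L. Tolomeo, \emph{Global dynamics for the two-dimensional stochastic nonlinear wave equations}, Int. Math. Res. Not. (2022).
\bibitem{Jar} C. Jarzynski, \emph{Nonequilibrium equality for free energy differences}, Phys. Rev. Lett. 78 (1997).
\bibitem{LS} G. Lawler, A. Sokal, \emph{Bounds on the $L^2$ spectrum for Markov chains and Markov processes: a generalization of Cheeger's inequality}, Trans. Amer. Math. Soc. 309 (1988).
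\bibitem{Leh} J. Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. Henri Poincar\'e Probab. Stat. 49 (2013).
\bibitem{LL1} B. Li, J. Lu, \emph{Space-time HWI inequalities and the Wasserstein current for kinetic equations}, arXiv:2611.04831.
\bibitem{LL2} B. Li, J. Lu, \emph{Entropic hypocoercivity via the Polchinski flow: an application to the lattice sine-Gordon model}, arXiv:2610.35759.
\bibitem{Lu} J. Lu, \emph{A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics}, arXiv:2605.01933.
\bibitem{Mar} D. Martirosyan, \emph{Exponential mixing for the white-forced damped nonlinear wave equation}, Evol. Equ. Control Theory 3 (2014).
\bibitem{Mic} L. Miclo, \emph{On hyperboundedness and spectrum of Markov operators}, Invent. Math. 200 (2015).
\bibitem{Seong} K. Seong, \emph{Exponential ergodicity for the stochastic hyperbolic sine-Gordon equation on the circle}, J. Stat. Phys. 191 (2024).
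\bibitem{Tal} M. Talagrand, \emph{Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. 6 (1996).
\bibitem{T20} L. Tolomeo, \emph{Unique ergodicity for a class of stochastic hyperbolic equations with additive space-time white noise}, Comm. Math. Phys. 377 (2020); arXiv:1811.06294.
\bibitem{T23} L. Tolomeo, \emph{Ergodicity for the hyperbolic $P(\Phi)_2$-model}, arXiv:2310.02190.
\bibitem{Vil} C. Villani, \emph{Topics in optimal transportation}, Amer. Math. Soc., 2003.
\bibitem{Wang} F.-Y. Wang, \emph{Criteria of spectral gap for Markov operators}, J. Funct. Anal. 266 (2014).
\end{thebibliography}
\end{document}
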